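\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}

\title{Fitting Tree Metrics in the Maximum Norm has\\ Hardness Threshold $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Numerical taxonomy asks for the tree metric that is closest to a given table of distances. For the maximum norm, Agarwala, Bafna, Farach, Paterson and Thorup proved thirty years ago that the problem can be approximated within a factor $3$, and that factors below $9/8$ are NP-hard. We show that the threshold is $3/2$: every smaller factor is NP-hard, and every larger factor can be achieved in quasi-polynomial time. We also give a polynomial-time $2$-approximation. One step of the reduction resembles the witness technique by which Dupr\'e la Tour, Lafond and Ndiaye proved the hardness of recognizing leaf powers.
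\end{abstract}

\section{Introduction}

A recurring task in the study of finite metric spaces is to replace given distances by simpler ones, while changing them as little as possible. \emph{Tree metrics}, the distances between the leaves of an edge-weighted tree, are among the most useful targets. They describe an ideal evolutionary history, and measured distances between species can be viewed as a noisy copy of such a metric~\cite{CE67}. Recovering a tree from these measurements is known as \emph{numerical taxonomy}.

This paper is about the worst error made on any pair. In the \emph{$\ell_\infty$ tree fitting} problem, the input is a table $D$ of distances on a set $S$ of $n$ points, and the goal is to find a weighted tree $T$ with leaf set $S$ that minimizes
$$
\max_{i\neq j}|d_T(i,j)-D_{ij}|.
$$
We call this quantity the \emph{error} of $T$, and write $\OPT$ for its minimum. Guarantees in this norm hold for all pairs at once, and they have been used to learn stochastic models of evolution~\cite{FK99}.

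Agarwala, Bafna, Farach, Paterson and Thorup~\cite{ABFPT} gave a $3$-approximation for this problem in 1996, and proved that approximating it within a factor smaller than $9/8$ is NP-hard. Their algorithm became the standard route from ultrametrics to general trees in other norms as well. As far as we know, neither bound has been improved since; see~\cite{CG24,CDKP25} for recent accounts.

We determine where the hardness stops. Our first result raises the lower bound, on instances with only four different distances.

\begin{theorem}\label{thm:hard}
Given a metric $D$ whose nonzero values lie in $\{3,4,5,6\}$, it is NP-hard to distinguish between $\OPT\le 1$ and $\OPT=3/2$.
\end{theorem}

On such an instance, the star with all distances equal to $9/2$ has error at most $3/2$. It is therefore hard to beat a tree that ignores the input, even when a tree of error $1$ exists. Our second result matches this bound on all instances.

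\begin{theorem}\label{thm:qp}
For every $\eps\in(0,1]$, a tree of error at most $(3/2+\eps)\OPT$ can be computed deterministically in time $n^{O(\eps^{-2}\log n)}$ times a polynomial in the length of the input.
\end{theorem}

\begin{cor}
Consider the problem of approximating $\ell_\infty$ tree fitting within a constant factor $\rho\ge1$.
\begin{itemize}
\item If $\rho<3/2$, it is NP-hard.
\item If $\rho>3/2$, it is not NP-hard, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.
\end{itemize}
\end{cor}

We do not know whether the running time in Theorem~\ref{thm:qp} can be made polynomial. In polynomial time, we obtain the following improvement of the factor $3$.

\begin{theorem}\label{thm:two}
A tree of error at most $2\,\OPT$ can be computed deterministically in polynomial time.
\end{theorem}

\subsection{Overview of the Reduction and of the Algorithms}

A graph is a \emph{leaf power} if its vertices are the leaves of a weighted tree and its edges are the pairs whose distance is at most some threshold. Dupr\'e la Tour, Lafond and Ndiaye~\cite{DLN26} proved that recognizing these graphs is NP-complete. Their key idea is that one global threshold can enforce many comparisons between distances. A \emph{witness} that is adjacent to $v$ and not to $w$ must be closer to $v$ than to $w$, and the geometry of trees carries this comparison from the witness to other places in the tree.

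We bring the threshold view of leaf powers to tree fitting, where similar witnesses appear. In a tree of error less than $3/2$, the pairs with $D=3$ are below the threshold $9/2$, and the pairs with $D=6$ are above it. Witnesses are thus available as soon as an algorithm beats the star. The new difficulty is that we must also write down \emph{every other distance} to within $1$, without knowing the solution. The leaf roots built in~\cite{DLN26} contain a scaled copy of an unknown tree, so their distances are not predictable in this way. We instead reduce from Label Cover, and place the witnesses along the edges of a network that every satisfying assignment breaks into small pieces. The resulting tree is almost a star. If the instance is far from satisfiable, the comparisons enforced by the witnesses make the network too well connected to fit in any tree.

The algorithms rest on one principle. Suppose that the distances from some vertex of an optimal tree to all the leaves are known, each within an interval of length $\omega$. By repeatedly raising the lower ends of these intervals, we find a tree of error $\OPT+\omega/2$. A single row of $D$ gives $\omega=2\,\OPT$, and hence the factor $2$. A minimax argument shows that at a suitable vertex, averages of $O(\log n)$ truncated rows give $\omega$ close to $\OPT$, and hence the factor $3/2+\eps$.

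\subsection{Related work}

\paragraph{Fitting in the maximum norm:} The closest ultrametric can be found in polynomial time~\cite{FKW95}. It is obtained from the largest ultrametric below the input by adding a constant~\cite{CF00}. The algorithm of~\cite{ABFPT} fixes the distances to one leaf, and solves the ultrametric problem that remains. We use the same passage to ultrametrics, which also appears in Gromov's tree approximation lemma~\cite{Gromov}, and the same final shift. The step that we add is the correction of the distances to the root. For the closest line metric, H\aa stad, Ivansson and Lagergren~\cite{HIL03} gave a $2$-approximation and proved hardness below $7/5$. Gronau and Moran~\cite{GM07} proved hardness below $1.4$ for a different tree fitting problem, whose input assigns values to triples.

\paragraph{Other norms:} Constant-factor approximations are known for the total error~\cite{CDKPT21} and for the number of altered distances~\cite{Kip23,CG24}. These results do not improve the bounds for the maximum norm.

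\paragraph{Hardness of tree representations:} The reduction in~\cite{DLN26} starts from the triangle ordinal clustering problem of Shah and Farach-Colton~\cite{SF06}. Its authors later used quartet compatibility to prove the hardness of recognizing graphs of small mim-width~\cite{DLN25}. Both papers concern exact recognition. Our last step in the reduction is the argument, based on the Helly property, by which brambles obstruct tree decompositions~\cite{ST93}.

\paragraph{Quasi-polynomial enumeration:} Replacing a mixed strategy by a sample of logarithmic size is due to Alth\"ofer~\cite{Alt94} and to Lipton and Young~\cite{LY94}. Enumerating all such samples is the method of Lipton, Markakis and Mehta for approximate Nash equilibria~\cite{LMM03}. Our Lemma~\ref{lem:minimax} was suggested by Yannakakis's quasi-polynomial separation of cliques from stable sets~\cite{Yan91}.

\section{Approximating the Closest Tree}

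We first fix the terminology. An instance consists of a set $S$ of $n\ge3$ points and a symmetric matrix $D$ indexed by $S$, with non-negative rational entries and zero diagonal. The triangle inequality is not assumed. A \emph{tree on $S$} is a tree $T$ with non-negative edge weights whose set of leaves is $S$, and $d_T$ is the distance between its vertices. For a vertex $c$ of $T$, the \emph{depth vector} $h^c$ is given by $h^c_i=d_T(c,i)$ for $i\in S$. Inequalities between vectors are meant coordinatewise.

\begin{remark}
Nothing changes if points may be placed at internal vertices, since such a point can be moved to a new leaf through an edge of weight zero. If positive weights are required, zero weights can be raised at an arbitrarily small cost in the error. By suppressing vertices of degree $2$ and inserting edges of weight zero, we can also make any tree \emph{cubic}, meaning that its internal vertices have degree $3$. It then has $2n-3$ edges.
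\end{remark}

\subsection{Basic Properties}

The three statements of this subsection are standard. The first one is a rooted form of the four point condition~\cite{Bun74}.

\begin{lemma}\label{lem:gromov}
Let $c$ be a vertex of a tree $T$ on $S$, and let $g(i,j)=h^c_i+h^c_j-d_T(i,j)$. For all $i,j,k\in S$,
$$
0\le g(i,j)\le 2h^c_i\qquad\text{and}\qquad g(i,j)\ge\min\{g(i,k),g(k,j)\}.
$$
\end{lemma}

\begin{proof}
The number $g(i,j)/2$ is the length of the common initial part of the paths from $c$ to $i$ and from $c$ to $j$. An initial part of the path to $k$ that is shared with both of these paths is common to them.
\end{proof}

For the converse, give every edge $ij$ of the complete graph on $S$ a weight $W(i,j)\ge0$. The \emph{bottleneck function} of $W$ is defined for $i\ne j$ by
$$
\gamma(i,j)=\max_{P}\ \min_{ab\in E(P)}W(a,b),
$$
where $P$ ranges over the paths from $i$ to $j$. It can be read from a maximum spanning tree.

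\begin{lemma}\label{lem:build}
Let $\gamma$ be a bottleneck function, and suppose that $2x_i\ge\gamma(i,j)$ for all $i\neq j$. Then we can construct in polynomial time a tree $T$ on $S$ with $d_T(i,j)=x_i+x_j-\gamma(i,j)$ for all $i\ne j$.
\end{lemma}

\begin{proof}
Take a segment $[0,x_i]$ for each $i$, and glue the segments of $i$ and $j$ along $[0,\gamma(i,j)/2]$. Concatenating paths gives $\gamma(i,j)\ge\min\{\gamma(i,k),\gamma(k,j)\}$, so the gluing relation is transitive. The result is a tree in which the far ends of the segments have the required distances. Attach the leaf $i$ to the far end of its segment with weight zero, and delete any part that lies on no path between two points of $S$.
\end{proof}

\begin{claim}\label{cl:lp}
Suppose that $D$ is integral. For a fixed cubic tree, edge weights of minimum error exist and can be computed in polynomial time. This minimum error is a rational number with denominator at most $Q=(2n)^n$. In particular, so is $\OPT$.
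\end{claim}

\begin{proof}
This is a linear program in $2n-2$ non-negative variables, namely the weights and the error. Its coefficients are in $\{-1,0,1\}$ and its right-hand sides are integers. The optimum is attained at a vertex, whose denominators are at most $(2n)^n$ by Cramer's rule and Hadamard's inequality.
\end{proof}

\subsection{From Approximate Depths to a Tree}

Informally, the next lemma says that an uncertainty of $\omega$ on the depths costs only $\omega/2$ in the error.

\begin{lemma}\label{lem:complete}
There is a polynomial-time algorithm that takes $D$, rationals $\Delta,\omega>0$ and a vector $\ell\in\mathbb{Q}^S$, and either fails or returns a tree of error at most $\Delta+\omega/2$. It does not fail if some tree of error at most $\Delta$ has a vertex $c$ such that
$$
\ell_i\le h^c_i\le \ell_i+\omega\qquad\text{for all }i\in S.
$$
\end{lemma}

\begin{proof}
After scaling, we may assume that $D$, $\Delta$, $\ell$ and $\omega/4$ are integral. The algorithm maintains an integer vector $z$, initially zero. At each step it sets $x=\ell+z$, computes the bottleneck function $\gamma$ of
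$$
W(i,j)=\max\{0,\ x_i+x_j-D_{ij}-\Delta\},
$$
and sets $t(i,j)=x_i+x_j-\gamma(i,j)$. It then applies one of the following rules, if possible.
\begin{enumerate}
\item If $t(i,j)<D_{ij}-\Delta-\omega$ for some $i\ne j$, name the pair so that $z_i\le z_j$, and replace $z_i$ by $2z_i+1$.
\item If $\gamma(i,j)>2x_i+\omega/2$ for some $i\ne j$, replace $z_i$ by $z_i+\omega/4$.
\end{enumerate}
The algorithm fails as soon as some $z_i$ exceeds $\omega$. Rule 1 doubles $z_i+1$, and Rule 2 is applied at most five times to each point. The number of steps is thus $O(n\log\omega)$.

Suppose that no rule applies. By Rule 2, we can use Lemma~\ref{lem:build} with the values $x_i+\omega/4$. This gives a tree with distances $t(i,j)+\omega/2$, which we return. Since $\gamma(i,j)\ge W(i,j)$, and by Rule 1,
$$
D_{ij}-\Delta-\omega\le t(i,j)\le D_{ij}+\Delta .
$$
The error of the returned tree is therefore at most $\Delta+\omega/2$.

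Now let $T$ and $c$ be as in the statement, let $h=h^c$, and let $g$ be as in Lemma~\ref{lem:gromov}. We show that $x\le h$ at all times. This implies $z_i\le\omega$, so the algorithm does not fail. The inequality holds at the start. Assume that it holds before a step. Since $d_T(i,j)\le D_{ij}+\Delta$ and $g\ge0$, we have $W\le g$. Applying Lemma~\ref{lem:gromov} along a path then gives $\gamma\le g$.
\begin{itemize}
\item Suppose that Rule 1 is applied. We have $h_i+h_j-\gamma(i,j)\ge d_T(i,j)\ge D_{ij}-\Delta$, so
$$
(h_i-x_i)+(h_j-x_j)\ge D_{ij}-\Delta-t(i,j)\ge\omega+1,
$$
where the last inequality uses integrality. Also $h_j-x_j\le\omega-z_j$. Hence $h_i-x_i\ge z_j+1\ge z_i+1$, and $z_i+1$ is the amount added to $x_i$.
\item Suppose that Rule 2 is applied. Then $2h_i\ge g(i,j)\ge\gamma(i,j)>2x_i+\omega/2$, so $h_i>x_i+\omega/4$.
\end{itemize}
In both cases $x\le h$ still holds after the step.
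\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Scale $D$ so that it is integral, and fix $p\in S$. For $\Delta>0$, run Lemma~\ref{lem:complete} with $\ell_i=D_{pi}-\Delta$ and $\omega=2\Delta$. A successful run returns a tree of error at most $2\Delta$. If $\Delta\ge\OPT$, the run succeeds, because we can take for $c$ the leaf $p$ of an optimal tree.

Start with $a=0$ and $b=1+\max_{i,j}D_{ij}$, and bisect the interval $[a,b]$. The midpoint replaces $b$ if its run succeeds, and replaces $a$ otherwise. At all times $a\le\OPT$ and the run for $b$ succeeds. After polynomially many rounds $b-a<1/(2Q^2)$, and we have a tree of error less than $2\,\OPT+1/Q^2$. Make it cubic and optimize its weights by Claim~\ref{cl:lp}, obtaining an error $e$. The number $e-2\,\OPT$ is less than $1/Q^2$ and has denominator at most $Q^2$. It is therefore at most $0$.
\end{proof}

\subsection{Listing Approximate Depths}

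To reach the factor $3/2$, we need intervals that are half as long. From now on, $\eps\in(0,1]$ is such that $1/\eps$ is an integer.

\begin{proposition}\label{prop:list}
Given $D$ and a rational $\Delta>0$, we can list $n^{O(\eps^{-2}\log n)}$ vectors, each in time polynomial in $1/\eps$ and the input length, with the following property. If $\OPT\le\Delta$, then there are a tree of error at most $\Delta$, a vertex $c$ of this tree and a listed vector $\ell$ such that
$$
\ell_i\le h^c_i\le\ell_i+(1+5\eps)\Delta\qquad\text{for all }i\in S.
$$
\end{proposition}

The gain comes from the following lemma on matrices. Its two outcomes will correspond to the two sides of an edge of the tree.

\begin{lemma}\label{lem:minimax}
Let $E$ be a real matrix with finite index sets $I\times I'$ and all entries at most $\Delta$. Let $B\subseteq I$ and $B'\subseteq I'$ be non-empty sets such that the entries in $B\times B'$ are at least $-\Delta$. Then at least one of the following holds:
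\begin{enumerate}
\item There is a probability vector $\nu$ on $I'$ with $(E\nu)_i-(E\nu)_b\le\Delta$ for all $i\in I$ and $b\in B$.
\item There is a probability vector $\nu$ on $I$ with $(E^{\top}\nu)_i-(E^{\top}\nu)_b\le\Delta$ for all $i\in I'$ and $b\in B'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that both statements are false. Consider the zero-sum game in which one player picks $j\in I'$, the other picks $(i,b)\in I\times B$, and the first pays $E_{ij}-E_{bj}$. Since the first statement is false, the value of this game exceeds $\Delta$. By the minimax theorem, the second player has a mixed strategy that secures this value. Its marginals $\zeta$ on $I$ and $\mu$ on $B$ satisfy
$$
\zeta^{\top}E\nu-\mu^{\top}E\nu>\Delta\qquad\text{for every probability vector $\nu$ on $I'$}.
$$
In the same way, there are probability vectors $\zeta'$ on $I'$ and $\mu'$ on $B'$ with
$$
\nu^{\top}E\zeta'-\nu^{\top}E\mu'>\Delta\qquad\text{for every probability vector $\nu$ on $I$}.
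$$
Take $\nu=\mu'$ in the first inequality and $\nu=\zeta$ in the second. Their sum is $\zeta^{\top}E\zeta'-\mu^{\top}E\mu'>2\Delta$. This is impossible, since $\zeta^{\top}E\zeta'\le\Delta$ and $\mu^{\top}E\mu'\ge-\Delta$.
\end{proof}

Let $k=\lceil162\,\eps^{-2}\ln(4n)\rceil$. The list is built from three families, which depend only on $D$, $\Delta$ and $\eps$. The points chosen in their definitions need not be distinct.

\begin{itemize}
\item For $p,q,s\in S$, let $\delta_p=(D_{pq}+D_{ps}-D_{qs})/2$, and define $\delta_q$ and $\delta_s$ symmetrically. The vector given by $r_i=\max\{D_{ip}-\delta_p,\ D_{iq}-\delta_q,\ D_{is}-\delta_s\}$ is a \emph{rough vector}.
\item For $p,q,s\in S$, the set $\{i\in S: D_{ip}-D_{iq}\le D_{sp}-D_{sq}\}$ is a \emph{threshold set}. Taking $p=q$ shows that $S$ is a threshold set.
\item For a rough vector $r$, let $K^r_{ij}=\max\{D_{ij}-r_i-r_j,\,-9\Delta\}$. For $j_1,\dots,j_k\in S$, the vector given by $a_i=r_i+\frac1k\sum_{t=1}^kK^r_{ij_t}$ is an \emph{averaged vector}.
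\end{itemize}

Assume that $\OPT\le\Delta$, and take an optimal cubic tree. Call an edge \emph{long} if its weight exceeds $2\Delta$. Subdivide every other edge into \emph{short} edges of weight at most $\eps\Delta$, and call the resulting tree $T$. The two \emph{sides} of an edge are the sets of points in the two components left by its deletion.

\begin{claim}\label{cl:rough}
For every vertex $c$ of $T$, some rough vector $r$ satisfies $|r_i-h^c_i|\le4\Delta$ for all $i\in S$.
\end{claim}

\begin{proof}
The vertex $c$ is within distance $\Delta$ of a vertex $m$ of the original cubic tree. If $m$ is a leaf, let $p=q=s=m$. Otherwise, pick $p,q,s$ in the three components of $T-m$. Suppose that we compute $r$ with $d_T$ in place of $D$. Then $\delta_p=d_T(m,p)$, so $d_T(i,p)-\delta_p\le d_T(m,i)$, with equality if $m$ is on the path from $i$ to $p$. The same holds for $q$ and $s$, and equality occurs for at least one of the three. We thus obtain $r=h^m$. Using $D$ changes each coordinate by at most $5\Delta/2$, and $h^m$ differs from $h^c$ by at most $\Delta$ in each coordinate.
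\end{proof}

\begin{claim}\label{cl:sides}
Both sides of a long edge are threshold sets.
\end{claim}

\begin{proof}
Let $cc'$ have weight $L>2\Delta$. Pick $p$ on the side of $c$ and $q$ on the side of $c'$, and let $\theta=d_T(c,p)-d_T(c,q)$. The difference $d_T(i,p)-d_T(i,q)$ is at most $\theta$ on the side of $c$. On the side of $c'$, it is at least $d_T(c',p)-d_T(c',q)=\theta+2L$. Using $D$ changes each difference by at most $2\Delta$, and $2L>4\Delta$. So the side of $c$ is the threshold set given by its point $s$ that maximizes $D_{sp}-D_{sq}$. The other side is symmetric.
\end{proof}

Let $cc'$ be an edge of $T$, and let $B$ be the side of $c'$. We say that this edge is \emph{resolved at $c$} if there are an averaged vector $a$ and a threshold set $I\supseteq B$ such that
\begin{equation}\label{eq:resolved}
(a_i-h^c_i)-(a_b-h^c_b)\le(1+4\eps)\Delta\qquad\text{for all }i\in I\text{ and }b\in B.
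\end{equation}
In words, some translate of $a$ is a lower bound for the depths on all of $I$, and an accurate one on $B$.

\begin{lemma}\label{lem:resolved}
Every edge of $T$ is resolved at one of its ends at least.
\end{lemma}

\begin{proof}
Let $cc'$ be an edge, let $B$ be the side of $c'$, and let $B'$ be the side of $c$. If the edge is short, put $I=I'=S$. If it is long, put $I=B$ and $I'=B'$. These are threshold sets by Claim~\ref{cl:sides}.

Write $h=h^c$. Let $r$ be given by Claim~\ref{cl:rough}, and put $K=K^r$ and $\xi=h-r$, so that $|\xi_i|\le4\Delta$. For all $i,j\in S$, including $i=j$, we have $D_{ij}\le h_i+h_j+\Delta$. It follows that $|K_{ij}|\le9\Delta$. It also follows that the symmetric matrix
$$
E_{ij}=K_{ij}-\xi_i-\xi_j=\max\{D_{ij}-h_i-h_j,\ -9\Delta-\xi_i-\xi_j\}
$$
has all entries at most $\Delta$. If $i\in B$ and $j\in B'$, then $d_T(i,j)=h_i+h_j$, so $E_{ij}\ge-\Delta$. We can therefore apply Lemma~\ref{lem:minimax} to the restriction of $E$ to $I\times I'$.

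Suppose that the first outcome holds, with a vector $\nu$. Draw $j_1,\dots,j_k$ independently from $\nu$, and let $a$ be the corresponding averaged vector. By Hoeffding's inequality, for each $i$,
$$
\Pr\big[\,|a_i-r_i-(K\nu)_i|>\eps\Delta\,\big]\le2\exp(-k\eps^2/162)\le\frac1{2n}.
$$
Fix a draw for which none of these $n$ events occurs. We have
$$
r_i+(K\nu)_i-h_i=(E\nu)_i+\sum_j\nu_j\xi_j,
$$
and the last sum does not depend on $i$. Hence
\begin{equation}\label{eq:sampled}
(a_i-h_i)-(a_b-h_b)\le(1+2\eps)\Delta
\end{equation}
for all $i\in I$ and $b\in B$, and the edge is resolved at $c$.

If the second outcome holds, the same argument gives an averaged vector that satisfies~\eqref{eq:sampled} for all $i\in I'$ and $b\in B'$. Now replace $h$ by $h^{c'}$. For a short edge, this changes the left-hand side of~\eqref{eq:sampled} by at most $2\eps\Delta$. For a long edge it changes nothing, because $h^{c'}-h$ is constant on $I'=B'$. So the edge is resolved at $c'$.
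\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:list}]
Choose an averaged vector $a$, a threshold set $I$, a rough vector $r$, a point $p$, and an integer $m$ with $|m|\le4/\eps$. These choices define a vector $f$ by
$$
f_i=\begin{cases}a_i-a_p+r_p+m\eps\Delta&\text{if }i\in I,\\0&\text{otherwise.}\end{cases}
$$
There are at most $n^{k+10}(8/\eps+1)$ such vectors. For each collection of at most three of them, we list the coordinatewise maximum of the collection and the zero vector.

By Lemma~\ref{lem:resolved}, each edge of $T$ is unresolved at no more than one end. Since $T$ has more vertices than edges, there is a vertex $c$ at which all incident edges are resolved. Write $h=h^c$, and let $r$ be given by Claim~\ref{cl:rough} for $c$.

Consider an edge incident with $c$, with $B$, $a$ and $I$ as in~\eqref{eq:resolved}. Let $p\in I$ maximize $a_p-h_p$. Then $a_i-a_p+h_p$ is at most $h_i$ for $i\in I$, and at least $h_i-(1+4\eps)\Delta$ for $i\in B$. Let $m$ be the largest integer with $r_p+m\eps\Delta\le h_p$. Then $|m|\le4/\eps$, and the resulting vector $f$ satisfies
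$$
f_i\le h_i\ \text{ for all } i\in S,\qquad f_i\ge h_i-(1+5\eps)\Delta\ \text{ for all }i\in B.
$$
The vertex $c$ has at most three incident edges. Their sets $B$ cover $S$, except for $c$ itself if it is a leaf, and its depth is then $0$. The maximum of their vectors $f$ and the zero vector is the required $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qp}]
Let $e$ be the error of the tree given by Theorem~\ref{thm:two}. If $e=0$, return that tree. Otherwise, try each value $\Delta=(1+m\eps)e/2$ with $m\in\{0,1,\dots,1/\eps\}$. Since $e/2\le\OPT\le e$, one of these values satisfies $\OPT\le\Delta\le(1+\eps)\OPT$. For each $\Delta$, run Lemma~\ref{lem:complete} with $\omega=(1+5\eps)\Delta$ on every vector listed by Proposition~\ref{prop:list}. The best tree found has error at most
$$
\Big(1+\frac{1+5\eps}2\Big)(1+\eps)\OPT\le\Big(\frac32+7\eps\Big)\OPT.
$$
Rescaling $\eps$ gives the theorem.
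\end{proof}

\section{Beating the Factor $3/2$ is NP-Hard}

We now turn to Theorem~\ref{thm:hard}. From the previous section, we only need the definitions and Lemma~\ref{lem:build}.

\subsection{Tree Metric Properties}

The following lemma plays the role that the consequences of the four point condition play in~\cite{DLN26}. Informally, if a witness $u$ prefers $v$ to $w$, then so does every vertex on the way from $u$ to $v$.

\begin{lemma}\label{lem:witness}
Let $u,v,w,c$ be vertices of a weighted tree $T$. If $d_T(u,v)<d_T(u,w)$ and $c$ lies on the path from $u$ to $v$, then $d_T(c,v)<d_T(c,w)$.
\end{lemma}

\begin{proof}
We have $d_T(c,v)=d_T(u,v)-d_T(u,c)<d_T(u,w)-d_T(u,c)\le d_T(c,w)$.
\end{proof}

We also use the classical \emph{Helly property}: if subtrees of a finite tree pairwise share a vertex, then some vertex belongs to all of them.

\subsection{The Label Cover Problem}

An instance $\Phi$ consists of variables that take values in a finite alphabet $\Sigma$, and of a non-empty set of constraints. A constraint specifies two distinct variables and the pairs of values that they may take. The following is a standard consequence of the PCP theorem and of the parallel repetition theorem.

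\begin{theorem}[\cite{AS98,ALMSS98,Raz98}]\label{thm:lc}
There is a fixed alphabet $\Sigma$ for which it is NP-hard to distinguish satisfiable instances from instances in which every assignment satisfies less than a fraction $1/16$ of the constraints.
\end{theorem}

We call the instances of the second kind \emph{far from satisfiable}. We may assume that every constraint allows at least one pair, since otherwise the two cases are easy to tell apart. By adding values that no constraint allows, we may also assume that $|\Sigma|\ge5$.

An \emph{event} is an assignment of values to at least one and at most four variables. An event \emph{extends} each of its restrictions, including itself. Two events are \emph{exclusive} if they give different values to some variable. Given a constraint $e$ and variables $X,X'$, possibly equal, consider the set formed by $X$, $X'$ and the variables of $e$. The \emph{group} $Y(e,X,X')$ consists of the assignments to this set that satisfy $e$. Every group is non-empty.

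A set $\cA$ of events is \emph{admissible} if it meets every group, and contains every event that is extended by one of its members. For example, the events that agree with a satisfying assignment form an admissible set, in which no two events are exclusive. The next lemma shows that the situation is very different when there is no good assignment.

\begin{lemma}\label{lem:admissible}
Suppose that $\Phi$ is far from satisfiable, and let $\cA$ be admissible. Then:
\begin{enumerate}
\item There is a variable $X$ such that $\cA$ contains the event $X=s$ for five distinct values $s$.
\item For all variables $X,X'$, the set $\cA$ contains two exclusive events, each of which assigns both $X$ and $X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L(X)$ be the set of values $s$ such that $\cA$ contains $X=s$. If $e$ is a constraint on $X_1$ and $X_2$, then $\cA$ meets $Y(e,X_1,X_2)$, so $e$ allows a pair in $L(X_1)\times L(X_2)$. Suppose that all lists have size at most $4$. Give each variable an independent uniform value from its list, or any value if the list is empty. Each constraint is then satisfied with probability at least $1/16$, a contradiction.

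For the second statement, pick an event in $\cA\cap Y(e,X,X')$ for each constraint $e$. If no two of these events were exclusive, they would have a common extension to all variables. That assignment would satisfy $\Phi$.
\end{proof}

\subsection{Intuition of the Reduction}

We build a graph $H$ whose edges are labeled by events, and we want each edge to act as a switch. Its two ends should be on the same branch of the tree when its label is true, and on different branches otherwise. To this end, we replace the edge by paths that alternate between witnesses and \emph{markers}. Each marker in the interior of such a path stands for an event, and claims that this event is true by being close to the center of the tree. If the ends of the edge are on different branches, then every one of these paths passes through the center. Lemma~\ref{lem:witness} then prevents distant markers from claiming that the label is true.

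Two requirements govern the design of $H$. First, the distances in the intended tree must be predictable. We achieve this by giving exclusive labels to nearby edges, so that the true edges of any assignment are isolated from one another. Second, when $\Phi$ is far from satisfiable, the edges whose labels are claimed to be true must form a large connected subgraph. The first part of Lemma~\ref{lem:admissible} provides enough exclusive events to label a long path, which we call a spine. The second part provides links from this spine to all the others.

\subsection{The reduction}

We first define the graph $H$, whose vertices are called \emph{nodes}, and an event $\lambda(f)$ for each edge $f$.

\begin{itemize}
\item For each variable $X$ and each set $Z\subseteq\Sigma$ of five values, we create $66$ \emph{spines} of type $(X,Z)$.
\item Let $(P,P')$ be an ordered pair of distinct spines, with variables $X$ and $X'$. For each ordered pair $(\alpha,\beta)$ of exclusive events that both assign $X$ and $X'$, we create $66$ \emph{links} of type $(P,P',\alpha,\beta)$.
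\item A spine involved in $m$ links is a path with $4m$ edges, and different spines are disjoint. We divide this path into $m$ consecutive \emph{blocks} of four edges, one for each link. The middle node of a block is the \emph{port} of its link.
\item A link of type $(P,P',\alpha,\beta)$ is a path with two edges, from its port on $P$ to its port on $P'$, through a new node. Its edges have the labels $\alpha$ and $\beta$.
\item We label the edges of a spine of type $(X,Z)$ one at a time, along the path. Consider an edge in the block of a link with labels $\alpha$ and $\beta$. It receives a label $X=s$, where $s\in Z$ differs from $\alpha(X)$, from $\beta(X)$, and from the values on the (at most two) edges just before it. This is possible because $|Z|=5$.
\end{itemize}

Two edges of $H$ \emph{interfere} if they are equal, share an end, or have ends that are adjacent in $H$.

\begin{claim}\label{cl:network}
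Every edge of $H$ interferes with at most $13$ edges. Distinct edges that interfere have exclusive labels.
\end{claim}

\begin{proof}
The maximum degree of $H$ is $3$, which gives the bound $1+4+8=13$. No edge joins two different spines. Two distinct spine edges that interfere are therefore on the same spine, with at most one edge between them, and they give different values to its variable. An edge of a link interferes only with edges of that link and of its two blocks. The two labels of the link are exclusive, and the labels of its blocks were chosen to be exclusive with both.
\end{proof}

We next define a graph $G$, whose vertex set will be our set of points $S$. It contains the nodes of $H$, but not the edges of $H$. For each edge $f=pq$ of $H$ and each group $Y=\{\beta_1,\dots,\beta_k\}$, we add a path
$$
p,\ u_0,\ v_1,\ u_1,\ v_2,\ \dots,\ v_k,\ u_k,\ q
$$
with new interior vertices. This path is the \emph{$Y$-strand} of $f$. We use the following terms.

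\begin{itemize}
\item The vertices $u_t$ are \emph{witnesses}. The vertices $v_t$ and the nodes of $H$ are \emph{markers}.
\item The marker $v_t$ \emph{carries} the event $\beta_t$, and \emph{supports} every event that $\beta_t$ extends. A node of $H$ carries nothing and supports every event.
\item The \emph{home} of an interior vertex of a strand of $f$ is $f$. The home of a node is an edge of $H$ incident with it, chosen arbitrarily.
\item A pair of points is \emph{local} if their homes interfere.
\end{itemize}

The distances between distinct points are given in Table~\ref{tab:D}. Every edge of $G$ is a local pair formed by a witness and a marker, so the cases do not overlap.

\begin{table}[ht!]
\centering
\begin{tabular}{l|c}
Pair $\{a,b\}$ & $D_{ab}$\\
\hline
An edge of $G$ & $3$\\
\hline
A local pair of witnesses & $4$\\
\hline
A non-local pair: a witness with home $f$, and a marker that supports $\lambda(f)$ & $6$\\
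\hline
Any other pair & $5$
\end{tabular}
\caption{The instance $D$ built from $\Phi$.}
\label{tab:D}
\end{table}

All distances lie between $3$ and $6$, so $D$ is a metric. Since $\Sigma$ is fixed and an event involves at most four variables, there are polynomially many events, groups, spines and links. The construction thus takes polynomial time.

\subsection{Satisfying Assignments Give Trees of Error at Most $1$}

\begin{lemma}\label{lem:yes}
If $\Phi$ is satisfiable, then $\OPT\le1$.
\end{lemma}

\begin{proof}
Fix a satisfying assignment, and call an event \emph{true} if it agrees with this assignment. Every group contains a true event. An edge of $H$ is \emph{on} if its label is true, and \emph{off} otherwise. By Claim~\ref{cl:network}, two distinct edges that are on do not interfere.

Define $\chi:S\to\{0,1\}$ as follows. We set $\chi(a)=0$ if the home of $a$ is off and $a$ is either a witness or a marker that carries a true event. All other points, including all nodes, have $\chi(a)=1$. Let $W(a,b)=\chi(a)+\chi(b)$ for the edges $ab$ of $G$, and $W(a,b)=0$ for the other pairs. Its bottleneck function $\gamma$ takes values in $\{0,1,2\}$. Lemma~\ref{lem:build}, with $x_a=2+\chi(a)$, gives a tree $T$ such that
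$$
d_T(a,b)=4+\chi(a)+\chi(b)-\gamma(a,b).
$$

\begin{claim}\label{cl:gamma}
For all distinct $a,b\in S$:
\begin{enumerate}
\item $d_T(a,b)\ge3+\max\{\chi(a),\chi(b)\}$.
\item If $a$ is a marker with $\chi(a)=0$, then $\gamma(a,b)=0$.
\item If $\gamma(a,b)>0$, then $\{a,b\}$ is local.
\end{enumerate}
\end{claim}

\begin{proof}
Every pair that contains $a$ has weight at most $\chi(a)+1$, and similarly for $b$. Hence $\gamma(a,b)\le1+\min\{\chi(a),\chi(b)\}$, which is the first statement.

Let $G^+$ be the spanning subgraph of $G$ formed by the edges of positive weight. Then $\gamma(a,b)>0$ exactly when $a$ and $b$ are in the same component of $G^+$. A marker with $\chi=0$ has two neighbors in $G$, and both are witnesses whose home is off. It is thus isolated in $G^+$, which proves the second statement.

Every strand of an edge that is off contains such an isolated marker, because its group contains a true event. So two nodes can be in the same component of $G^+$ only if they are joined in $H$ by a path of edges that are on. Such a path has at most one edge. Now take a component of $G^+$. If it has no node, it lies in the interior of one strand, and all its points have the same home. Otherwise, its nodes are among the two ends $p,q$ of some edge of $H$. The home of each of its points is then incident with $p$ or $q$, and any two such edges interfere.
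\end{proof}

We now go through the rows of Table~\ref{tab:D}.
\begin{itemize}
\item If $D_{ab}=3$, then $ab$ is an edge of $G$, so $\chi(a)+\chi(b)\le\gamma(a,b)\le2$. Hence $2\le d_T(a,b)\le4$.
\item If $D_{ab}=4$, then $d_T(a,b)\ge3$ by Claim~\ref{cl:gamma}. If $\chi(a)+\chi(b)\le1$, then $d_T(a,b)\le5$. Otherwise, the homes of the two witnesses are on and interfere, so they are the same edge. All points on the strands of this edge have $\chi=1$, so $\gamma(a,b)=2$ and $d_T(a,b)=4$.
\item If $D_{ab}=6$, let $a$ be the witness and $f$ its home. The pair is not local, so $\gamma(a,b)=0$. If $\chi(b)=0$, then $b$ carries a true event that extends $\lambda(f)$. In that case $f$ is on and $\chi(a)=1$. Hence $5\le d_T(a,b)\le6$.
\item If $D_{ab}=5$, then $d_T(a,b)\le6$. Suppose that $d_T(a,b)<4$. By the first part of Claim~\ref{cl:gamma}, $\chi(a)=\chi(b)=0$, and therefore $\gamma(a,b)>0$. By the other two parts, $\{a,b\}$ is a local pair of witnesses. This contradicts $D_{ab}=5$.
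\end{itemize}
Thus $|d_T(a,b)-D_{ab}|\le1$ for every pair.
\end{proof}

\subsection{Instances Far from Satisfiable Force Error $3/2$}

Throughout this subsection, $\Phi$ is far from satisfiable. We suppose that $T$ is a tree on $S$ of error less than $3/2$, and look for a contradiction. We only use the following consequence:
\begin{equation}\label{eq:threshold}
D_{ab}=3\ \Longrightarrow\ d_T(a,b)<9/2,\qquad\qquad D_{ab}=6\ \Longrightarrow\ d_T(a,b)>9/2.
\end{equation}

Fix a vertex $c$ of $T$. For a group $Y$, let $M_Y$ be the set of markers that lie on the $Y$-strand of some edge. It includes all nodes of $H$. Define
$$
\tau=\max_{Y}\ \min_{w\in M_Y}d_T(c,w),
$$
and let $Y^*$ be a group that attains the maximum. Let $\cA_c$ be the set of events that are supported by some marker $w$ with $d_T(c,w)\le\tau$.

\begin{claim}\label{cl:admissible}
The set $\cA_c$ is admissible.
\end{claim}

\begin{proof}
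A marker that supports an event also supports its restrictions. For every group $Y$, some $w\in M_Y$ has $d_T(c,w)\le\tau$. This marker is a node or carries an event of $Y$, and in both cases it supports an event of $Y$.
\end{proof}

An edge $pq$ of $H$ \emph{crosses} $c$ if $c$ lies on the path from $p$ to $q$ in $T$, ends included. The witnesses give the following bound.

\begin{claim}\label{cl:cross}
For every $\alpha\in\cA_c$, at most $13$ edges with label $\alpha$ cross $c$.
\end{claim}

\begin{proof}
Let $w$ be a marker that supports $\alpha$ and has $d_T(c,w)\le\tau$. Let $f$ be an edge with label $\alpha$ that does not interfere with the home of $w$. By Claim~\ref{cl:network}, it suffices to show that $f$ does not cross $c$.

Suppose that it does. The paths of $T$ between consecutive points of the $Y^*$-strand of $f$ form a walk between the ends of $f$, so one of these paths contains $c$. That path joins a witness $u$ with home $f$ to a marker $v\in M_{Y^*}$. We have $D_{uv}=3$ and $D_{uw}=6$, so $d_T(u,v)<d_T(u,w)$ by~\eqref{eq:threshold}. Lemma~\ref{lem:witness} gives
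$$
d_T(c,v)<d_T(c,w)\le\tau.
$$
But every marker of $M_{Y^*}$ is at distance at least $\tau$ from $c$, by the choice of $Y^*$.
\end{proof}

\begin{claim}\label{cl:bramble}
There is a connected subgraph $H_c$ of $H$ that contains an entire spine and a node of every spine, and none of whose edges crosses $c$.
\end{claim}

\begin{proof}
By Claim~\ref{cl:admissible} and Lemma~\ref{lem:admissible}, there are a variable $X$ and a set $Z$ of five values such that $\cA_c$ contains $X=s$ for all $s\in Z$. By Claim~\ref{cl:cross}, at most $65$ edges with these five labels cross $c$. Among the $66$ spines of type $(X,Z)$, there is thus a spine $P$ in which no edge crosses $c$.

Let $P'$ be any other spine, with variable $X'$. By Lemma~\ref{lem:admissible}, $\cA_c$ contains exclusive events $\alpha$ and $\beta$ that both assign $X$ and $X'$. At most $26$ edges with these two labels cross $c$. So there is a link of type $(P,P',\alpha,\beta)$ in which no edge crosses $c$. We let $H_c$ be the union of $P$ and of one such link for each $P'$.
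\end{proof}

\begin{lemma}\label{lem:no}
If $\Phi$ is far from satisfiable, then $\OPT\ge3/2$.
\end{lemma}

\begin{proof}
Otherwise a tree $T$ as above exists, and Claim~\ref{cl:bramble} gives a graph $H_c$ for every vertex $c$ of $T$. Let $T_c$ be the union of the paths of $T$ that join the two ends of an edge of $H_c$. Since $H_c$ is connected, $T_c$ is a subtree of $T$. It contains all nodes of $H_c$, and it does not contain $c$.

For any two vertices $c$ and $c'$, the graph $H_c$ contains an entire spine, and $H_{c'}$ contains a node of that spine. Hence $T_c$ and $T_{c'}$ share a vertex. By the Helly property, some vertex $c^*$ belongs to every $T_c$. In particular $c^*\in T_{c^*}$, a contradiction.
\end{proof}

The star whose edges all have weight $9/4$ shows that $\OPT\le3/2$ in every case. Theorem~\ref{thm:hard} now follows from Theorem~\ref{thm:lc} and Lemmas~\ref{lem:yes} and~\ref{lem:no}.

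\section{Conclusion}

Unless NP has quasi-polynomial-time algorithms, $3/2$ is the factor at which $\ell_\infty$ tree fitting ceases to be NP-hard. The two bounds meet for the same reason. In the reduction, the depth of every leaf is known up to an interval of length $1$, and this is the accuracy that Proposition~\ref{prop:list} approaches on any instance with $\OPT\le1$.

The main question that we leave open is the best factor in polynomial time, which lies between $3/2$ and $2$ if $\mathrm{P}\ne\mathrm{NP}$. The only superpolynomial step of our algorithm is the enumeration of averaged vectors. Can this step be avoided, or does some factor above $3/2$ require quasi-polynomial time under the Exponential Time Hypothesis? It would also be interesting to know whether correcting the depths, as in Lemma~\ref{lem:complete}, helps in other norms, where the passage from trees to ultrametrics in~\cite{ABFPT} also costs a factor $3$.

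\end{document}
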